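# Tensor factor models of every low-rank format: slicing and group-wise PCA estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The signal of a tensor factor model may be given a Tucker, CP, tensor-network, additive or other low-rank form, and each form has so far required its own estimator and theory. We treat all of them at once. A *format* is any set of tensors closed under linear maps along the modes. We show that every format has an explicit effective dimension $\nu$, and that its minimax risk is of order $\sigma^2\nu$. We then construct a single polynomial-time estimator, which is told neither the format nor the ranks, with risk $O\{\sigma^2(\nu+\sqrt N)\}$ over every format, where $N$ is the number of observed entries. No condition on factor strength, conditioning or incoherence is needed. The sub-Gaussian noise may be dependent across modes and time, and the format may be misspecified. Under the tensor PCA conjecture, the exponent of $N$ cannot be lowered for any format. The main tool is a dimension-free stability theorem: a tensor close to a format is close to a short sum of products built from its own random slices.

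## 1 Introduction

Trade flows, multilayer networks and video are recorded as sequences of tensors. A tensor factor model splits each observation into a low-rank signal and noise,
$$\mathcal X_t=\mathcal S_t+\mathcal E_t\in\mathbb R^{p_1\times\cdots\times p_D},\qquad t\in[T].$$
Zhang, Li, Liu and Guo (2022) take a Tucker signal $\mathcal S_t=\mathcal F_t\times_1\mathbf A_1\cdots\times_D\mathbf A_D$ and estimate it by matricization, principal component analysis (PCA), projection and iteration. They note that theory for the various low-rank structures is undeveloped, and they argue that one mode-wise principle underlies spectral estimation at every order. This raises a general question. Which low-rank structures can such operations estimate, and how accurately?

We answer this question for the signal part. Stack the observations along a last mode of size $p_K=T$, where $K=D+1$, and write
$$X=M+E,\qquad N=p_1\cdots p_K\ge2,\qquad p_B=\prod_{d\in B}p_d\quad(B\subseteq[K]). \tag{1.1}$$

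**Definition.** A *format* $\mathbb F$ is a set of real order-$K$ tensors, of all sizes and not all zero, such that $Y\times_1\Phi_1\cdots\times_K\Phi_K\in\mathbb F$ for every $Y\in\mathbb F$ and all conformable matrices $\Phi_d$. Its members of size $p_1\times\cdots\times p_K$ form the set $\mathbb F_p$. A set of modes $B$ is *free* if $\mathbb F$ contains every tensor whose modes outside $B$ have size one. The *effective dimension* is
$$\nu(\mathbb F)=\max\{p_B:B\text{ is free}\}.$$

The Tucker, CP, tensor-train, tensor-ring, vectorized and mode-wise additive models with bounded ranks are formats. So are their sums, intersections and closures. Our main result is that one polynomial-time estimator $\widehat M$ satisfies
$$\sup_{M\in\mathbb F_p}\mathbb E\|\widehat M-M\|_F^2\le C_{\mathbb F}\,\sigma^2\{\nu(\mathbb F)+\sqrt N\}\qquad\text{for every format }\mathbb F. \tag{1.2}$$
The first term is the minimax rate. The second is computationally necessary, up to $N^{o(1)}$, under the tensor PCA conjecture.

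### 1.1 Motivation: matricization after slicing

Let $i,j,k$ index exporters, importers and products, and consider the pairwise model
$$s_{t,ijk}=a_{ij}^\top f_{kt}+b_{ik}^\top g_{jt}+c_{jk}^\top h_{it}, \tag{1.3}$$
with vectors of fixed length. Each term has a low-rank matricization, but every matricization of the sum has full rank in general. The terms may also nearly cancel. Truncating the spectrum of a matricization therefore does not estimate the signal.

Something does survive. If every mode but the first is projected onto $n$ directions, with $n$ a large constant, the columns of the mode-1 matricization become linearly dependent. The same holds in any format that omits some tensor, because independent columns could be mapped to every small tensor. We turn this rank deficiency into two quantitative statements. First, a low-rank tensor has a decomposition with little cancellation, so PCA on groups of modes can always reduce a large error. Second, an approximately low-rank tensor can be rounded to low rank, so the rank stays bounded during iteration.

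### 1.2 Related works

**Estimation in a given format.** Tucker signals are studied by Zhang and Xia (2018), Chen, Yang and Zhang (2022), Zhang et al. (2022) and Chen and Lam (2024). Tensor trains are studied by Zhou et al. (2022), and mode-wise additive signals by Tang, Yuan and Zhang (2023). For sums of terms that have low rank in different matricizations, Tomioka and Suzuki (2013) and Li et al. (2018) analyze convex programs under incoherence conditions, and Cai, Chen and Xiao (2019) propose backfitting. We know of no earlier polynomial-time estimator that attains the minimax rate uniformly even over (1.3).

**Algebraic structure.** Bik, Draisma and Eggermont (2019) prove that a proper Zariski-closed format has bounded partition rank, by differentiating one of its equations. Draisma and Karam (2023) and Bik, Draisma, Lampert and Ziegler (2025) obtain polynomial bounds, and the latter express a tensor through its own contractions. Karam (2022, 2023) uses slices to split the factors of a decomposition further. We borrow these algebraic ideas. Those results are exact and control neither norms nor perturbations. The stable versions, Theorem 4.1(b) and (c), are what make estimation possible.

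**Other works.** Our slice projection extends the randomized range finder of Halko, Martinsson and Tropp (2011). The iteration combines orthogonal greedy approximation (Barron et al., 2008) with approximate projections (Hegde, Indyk and Schmidt, 2015). The semidefinite step follows the relaxations of Hopkins, Shi and Steurer (2015) and Barak and Moitra (2016); see d'Orsi et al. (2022) for their analysis through Gaussian complexity. The moment method for partial transposes appears in Aubrun (2012) and Montanaro (2013). The penalty follows Birgé and Massart (2001).

### 1.3 Organization

Section 2 constructs the rounding procedure and Section 3 the estimator. Section 4 states the assumptions and theorems, and Section 5 concludes. All proofs are in the Supplement that follows.

Throughout, $V_B=\bigotimes_{d\in B}\mathbb R^{p_d}$ with $V_\emptyset=\mathbb R$, the norm $\|\cdot\|$ is the Frobenius norm, and $P_{\mathcal W}$ is the orthogonal projection onto $\mathcal W$. Fix $\varepsilon\in(0,1/10]$. Constants $C$ and exponents $c$ depend only on $K$ and $\varepsilon$, and may change from line to line. The integers $r$ and $n$ are at least 2, so constants can be absorbed into $r^c$ or $n^c$.

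## 2 Slice projection and rounding

A family $\mathscr S$ of subsets of $[K]$ is *admissible* if it contains the singletons and is closed under taking subsets. An *$\mathscr S$-atom* is a product $\bigotimes_{B\in\pi}Y_B$, where $\pi$ partitions $[K]$ into blocks from $\mathscr S$ and $Y_B\in V_B$. Let $\operatorname{rk}_{\mathscr S}Y$ be the least number of atoms with sum $Y$, and put
$$\|Y\|_{\mathscr S}=\max\{\langle Y,A\rangle:A\text{ is an }\mathscr S\text{-atom},\ \|A\|=1\}.$$
The singletons give the CP rank, and the proper subsets give the partition rank.

For $w=\bigotimes_{d\notin B}w_d$, the *$B$-slice* $Y[w]\in V_B$ is the contraction of $Y$ with $w$. We call $w$ a *Gaussian product* if the $w_d$ are independent standard Gaussian vectors. In that case $\mathbb E\|Y[w]\|^2=\|Y\|^2$.

### 2.1 Slice projection

Let $Y$ have order $k\ge2$, with modes numbered $1,\dots,k$. Given $n$, put $m=n^{k-1}$, and draw independent standard Gaussian vectors $g_{d,a}$ in mode $d$, for $d\in[k]$ and $a\in[m]$. Define
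$$\mathcal I(Y)=\operatorname{span}\Big\{Y\Big[\bigotimes_{d\notin B'}g_{d,a_d}\Big]\otimes Z:\ 1\in B'\subsetneq[k],\ a_d\in[m],\ Z\in V_{[k]\setminus B'}\Big\},$$
and let $\Pi(Y)=P_{\mathcal I(Y)}Y$. This is a linear least squares fit. It is a sum of fewer than $(m+1)^{k-1}$ products, one for each slice.

### 2.2 Rounding

Fix $\mathscr S$ and $n$. We keep a working tensor $Y'$, stored as a sum of products. Initially it is the input $Y$, regarded as one term with the single block $[K]$. Visit the sets $B\notin\mathscr S$ in order of nonincreasing cardinality, and for each do the following.

1. Write $Y'=Y_0+\sum_jy_j\otimes z_j$, where the sum collects the terms having $B$ as a block, with $y_j\in V_B$.
2. Let $\mathcal Z=\operatorname{span}\{z_j\}$ have dimension $l$. Draw Gaussian products $w_1,\dots,w_l\in V_{B^c}$, and find $\zeta_1,\dots,\zeta_l\in\mathcal Z$ with $\langle\zeta_b,w_{b'}\rangle=\delta_{bb'}$. For $B=[K]$ this means $w_1=\zeta_1=1$.
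3. Using fresh Gaussian vectors in each $\Pi$, and expanding each $\zeta_b$ in the $z_j$, replace $Y'$ by
$$Y''=Y_0+\sum_{b=1}^l\big\{\Pi(Y'[w_b])-Y_0[w_b]\big\}\otimes\zeta_b. \tag{2.1}$$

Run this procedure $N$ times independently, and let $\operatorname{Round}_{\mathscr S,n}(Y)$ be the result closest to $Y$.

## 3 Iterative group-wise PCA estimation

Let $L_0=\max(\sqrt N,p_1,\dots,p_K)$. For a level $L\ge L_0$, put $\mathscr S_L=\{B:p_B\le L\}$ and $\operatorname{rk}_L=\operatorname{rk}_{\mathscr S_L}$. A *grouping* is an ordered partition $(B_1,B_2,B_3)$ of $[K]$ into possibly empty members of $\mathscr S_L$. Every $\mathscr S_L$-atom is a product over some grouping. Indeed, among four or more blocks the two smallest have joint dimension at most $\sqrt N$, and can be merged.

Fix a grouping. For a matrix $\rho$ on $V_{B_1}\otimes V_{B_2}$, let $\rho_1$ and $\rho_2$ be its partial traces, acting on $V_{B_1}$ and $V_{B_2}$. Let $\rho^\Gamma_{(i,j),(i',j')}=\rho_{(i,j'),(i',j)}$. Call $\rho$ *feasible* if
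$$\operatorname{tr}\rho=1,\qquad\rho^\Gamma=\rho,\qquad0\preceq\rho\preceq\rho_1\otimes I,\qquad\rho\preceq I\otimes\rho_2. \tag{3.1}$$
Write $\mathbf Y$ for the matricization of $Y$ with columns indexed by $B_3$, and define
$$|Y|_\rho^2=\operatorname{tr}(\rho\,\mathbf Y\mathbf Y^\top),\qquad|Y|_L=\max_{\text{groupings}}\ \max_{\rho\text{ feasible}}|Y|_\rho.$$
Since $uu^\top\otimes vv^\top$ is feasible for unit vectors $u,v$, we have $\|Y\|_{\mathscr S_L}\le|Y|_L\le\|Y\|$.

The *group-wise PCA* of a tensor $R$ uses semidefinite programming to find a grouping and a feasible $\rho$ with $|R|_\rho\ge|R|_L/2$. It returns the subspace
$$\operatorname{PCA}_J(R)=U_1\otimes U_2\otimes V_{B_3},$$
where $U_i$ is spanned by the top $J$ eigenvectors of $\rho_i$, or by all of them if there are fewer. When $B_2$ is empty, maximizing $|R|_\rho$ just finds the first principal component of a matricization.

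**Algorithm 1.** Input: $X$, a rank $r$ and a level $L$. Put $J=r^{c_1}$ and $Y^{(0)}=X$. For $s=0,\dots,\lceil\log_2N\rceil-1$:

1. Set $M_0=\operatorname{Round}_{\mathscr S_L,r+1}(Y^{(s)})$ and $\mathcal W_0=\{0\}$.
2. For $j=0,\dots,J-1$, set $\mathcal W_{j+1}=\mathcal W_j+\operatorname{PCA}_J\{P_{\mathcal W_j}^\perp(X-M_0)\}$.
3. Set $Y^{(s+1)}=M_0+P_{\mathcal W_J}(X-M_0)$.

Output: the last iterate, denoted $\widehat M_{r,L}$.

The final estimator $\widehat M$ is the candidate minimizing
$$\|X-\widehat M_{r,L}\|^2+\sigma^2r^{c_2}L\quad\text{over}\quad2\le r\le N,\quad L\in\{\max(p_B,L_0):B\subseteq[K]\}. \tag{3.2}$$
The integers $c_1$ and then $c_2$ are chosen large enough in terms of $K$ and $\varepsilon$. Apart from the data, the only input is the noise bound $\sigma$.

**Remark 1.** (Computation) We count real arithmetic operations and allow Gaussian sampling and eigendecomposition. Each candidate requires $r^cN\log N$ least squares fits, eigendecompositions and constant-factor semidefinite programs, all of polynomial size. Hence $\widehat M$ is computable in time polynomial in $N$.

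**Remark 2.** (Comparison with IPmoPCA) The iterative estimator IPmoPCA of Zhang et al. (2022) applies PCA to single modes and keeps the ranks fixed by discarding eigenvectors. Algorithm 1 applies PCA to groups of modes of the residual. Rounding replaces spectral truncation, which is unavailable in (1.3).

## 4 Theoretical results

### 4.1 Assumptions

The signal $M$ is a fixed parameter. Random factors independent of the noise are covered by conditioning.

**Assumption 1.** *Noise.* For every tensor $A$, $\mathbb E\exp\langle E,A\rangle\le\exp(\sigma^2\|A\|^2/2)$.

This includes all centered Gaussian noise whose covariance has operator norm at most $\sigma^2$, with any dependence across modes and time. The next assumption is used only in Theorem 4.4(b).

**Assumption 2.** *Tensor PCA conjecture.* Fix any $k\ge3$ and $\eta>0$. Let $G\in(\mathbb R^q)^{\otimes k}$ be standard Gaussian, let $u_1,\dots,u_k$ be independent uniform unit vectors, and let $\lambda^2=q^{k/2-\eta}$. No randomized polynomial-time test distinguishes $G$ from $\lambda u_1\otimes\cdots\otimes u_k+G$ with errors tending to zero along an infinite sequence of $q$.

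See Richard and Montanari (2014), Hopkins et al. (2015) and Zhang and Xia (2018) for this threshold and evidence for it.

### 4.2 Theoretical properties

**Theorem 4.1 (Structure and stability).**

(a) The free sets of a format $\mathbb F$ form an admissible family $\mathscr S$, and $\operatorname{rk}_{\mathscr S}$ is bounded on $\mathbb F$.

Now let $\mathscr S$ be any admissible family, and let $\operatorname{rk}_{\mathscr S}M\le r$.

(b) $M$ is a sum of at most $r^c$ atoms $A_j$ with $\sum_j\|A_j\|\le r^c\|M\|$. Consequently
$$|\langle G,M\rangle|\le r^c\,\|G\|_{\mathscr S}\,\|M\|\qquad\text{for every tensor }G. \tag{4.1}$$

(c) For every $Y$, the tensor $\widetilde Y=\operatorname{Round}_{\mathscr S,r+1}(Y)$ has $\operatorname{rk}_{\mathscr S}\widetilde Y\le r^c$. With probability at least $1-2^{-N}$, it satisfies $\|\widetilde Y-M\|\le r^c\|Y-M\|$.

None of these bounds involves the mode sizes. Some increase of rank is necessary in (b), because shortest decompositions of bounded tensors can have diverging terms (de Silva and Lim, 2008).

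**Theorem 4.2 (Arbitrary noise).** Fix any tensors $M$ and $E$, any $L\ge L_0$, and any $M^\circ$ with $\operatorname{rk}_LM^\circ\le r$. Then $\operatorname{rk}_L\widehat M_{r,L}\le r^c$. With probability at least $1-N2^{-N}$ over the algorithm's own randomness,
$$\|\widehat M_{r,L}-M\|\le(1+\varepsilon)\|M-M^\circ\|+r^c|E|_L.$$

With $E=0$, this gives a polynomial-time $(1+\varepsilon)$-approximation to the best fit from any format, using a bounded number of atoms.

**Theorem 4.3 (One estimator for all formats).** Under Assumption 1, for every $M$, every $r\ge2$ and every $L\ge L_0$,
$$\mathbb E\|\widehat M-M\|^2\le(1+7\varepsilon)\inf_{\operatorname{rk}_LM^\circ\le r}\|M-M^\circ\|^2+r^c\sigma^2L. \tag{4.2}$$
In particular, for every format $\mathbb F$ there is a constant $C_{\mathbb F}$, depending only on $\mathbb F$ and $\varepsilon$, such that for all sizes and all $M$,
$$\mathbb E\|\widehat M-M\|^2\le(1+7\varepsilon)\operatorname{dist}^2(M,\mathbb F_p)+C_{\mathbb F}\,\sigma^2\{\nu(\mathbb F)+\sqrt N\}.$$

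**Theorem 4.4 (Optimality).** Let $\mathbb F$ be any format.

(a) The minimax risk over $M\in\mathbb F_p$ and all noise satisfying Assumption 1 lies between $\sigma^2\nu(\mathbb F)$ and $C_{\mathbb F}\sigma^2\nu(\mathbb F)$.

(b) Suppose Assumption 2 holds, the noise entries are independent $N(0,\sigma^2)$, and $\eta>0$. No polynomial-time estimator has maximal risk at most $\sigma^2N^{1/2-\eta}$ over $\mathbb F_p$ along a sequence of sizes with $N\to\infty$.

Thus $\widehat M$ is minimax rate-optimal, unconditionally, whenever $\nu\gtrsim\sqrt N$. Under Assumption 2, a format has a polynomial gap between its statistical and computational rates exactly when $\nu$ is polynomially smaller than $\sqrt N$.

**Remark 3.** (Comparison of rates) Table 1 gives examples.

*Table 1. Risks divided by $\sigma^2$, for $D=3$, $p_1=p_2=p_3=T=q$ and fixed ranks.*

| Format | Size of largest free set | Minimax risk | Bound for $\widehat M$ |
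|---|---|---|---|
| Tucker, CP, tensor train, tensor ring | 1 | $q$ | $q^2$ |
| Pairwise model (1.3) | 2 | $q^2$ | $q^2$ |
| Vectorized, $\sum_jf_{tj}\mathcal A_j$ | 3 | $q^3$ | $q^3$ |
| Additive, $\sum_d\mathcal F_{d,t}\times_d\mathbf A_d$ | 3 | $q^3$ | $q^3$ |
| Sum of all the above | 3 | $q^3$ | $q^3$ |

These are worst-case rates. For sufficiently strong Tucker signals, orthogonal iteration attains the smaller rate $\sigma^2\nu$ (Zhang and Xia, 2018).

**Remark 4.** (Loadings) In a general format the individual terms need not be identifiable, which is why we estimate the signal. If a matricization of $M$ has rank $k$ and smallest nonzero singular value $\lambda$, the top $k$ singular vectors of the same matricization of $\widehat M$ estimate its loading space with $\sin\Theta$ error at most $2\|\widehat M-M\|/\lambda$, by Wedin's theorem.

## 5 Conclusion

Closure under mode-wise linear maps, together with the list of free sets, determines both the statistical rate of a tensor factor model and, conjecturally, its computational rate. One procedure attains the latter for all formats simultaneously. The exponent $c$ is large and has not been optimized, so optimality is claimed only for fixed ranks, and we make no claim about practical speed. The output may have larger rank than the signal. Sharp dependence on the rank and distribution theory for general formats are not addressed here.

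---

# Supplement: proofs

## S1 Structure and stability

A tensor $W$ of order $k\ge2$ is *$n$-deficient* if, for all vectors $h_{d,a}$ with $2\le d\le k$ and $a\in[n]$, the $n^{k-1}$ fibers $W[h_{2,a_2}\otimes\cdots\otimes h_{k,a_k}]$ are linearly dependent. A tensor is *$(\mathscr S,n)$-deficient* if all its $B$-slices with $B\notin\mathscr S$ are $n$-deficient. The modes of a slice are numbered in increasing order.

**Lemma 1.** (i) If $\operatorname{rk}_{\mathscr S}M<n$, then $M$ is $(\mathscr S,n)$-deficient. (ii) The family $\mathscr S$ of free sets of a format $\mathbb F$ is admissible, and for some $n$ every member of $\mathbb F$ is $(\mathscr S,n)$-deficient.

*Proof.* (i) Let $B\notin\mathscr S$ have $k$ elements. No block of an atom contains $B$. A $B$-slice of an atom is therefore a product in which the factor containing the first mode has order at most $k-1$. Its fibers span a space of dimension at most $n^{k-2}$. For a sum of fewer than $n$ atoms, the dimension is less than $n^{k-1}$.

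(ii) Subsets of free sets are free. A nonzero tensor can be mapped to every rank-one tensor, so singletons are free. For each non-free $B$, choose $Q_B\notin\mathbb F$ whose modes outside $B$ have size one. Let $n\ge2$ bound all mode sizes of these finitely many tensors.

Suppose a $B$-slice of a member of $\mathbb F$ had $n^{k-1}$ independent fibers as above. A linear map on its first mode could send them to any prescribed vectors. Mode products would then produce $Q_B$ padded with zeros, and hence $Q_B$ itself, a contradiction. ∎

Put $m=n^{k-1}$. For vectors $g=(g_{d,a})$, define the array
$$Y(g)_e=\langle Y,g_{1,e_1}\otimes\cdots\otimes g_{k,e_k}\rangle,\qquad e\in[m]^k.$$
A set $\alpha\subseteq[m]^k$ is a *matching* if any two of its elements differ in every coordinate.

**Lemma 2.** There is a nonzero polynomial $f$ such that $f(W(g))=0$ for all $n$-deficient $W$ and all $g$, and each monomial of $f$ is $\prod_{e\in\alpha}x_e$ for a matching $\alpha$ of size $m$.

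*Proof.* For $y\in\mathbb R^{m\times n\times\cdots\times n}$, let $P(y)$ be the determinant of its $m\times m$ mode-1 matricization. Choose $\chi:[m]\to[n]$ taking each value $m/n$ times, and substitute
$$y_{b,a_2,\dots,a_k}=\sum_{e:\ e_1=b,\ \chi(e_d)=a_d\ (d\ge2)}t_{2,e_2}\cdots t_{k,e_k}\,x_e.$$
Let $f(x)$ be the coefficient of $\prod_{d\ge2}\prod_{i\in[m]}t_{d,i}$ in $P(y)$. Each monomial of $f$ uses every index once in every mode, as required.

At $x=W(g)$, the columns of the matricization are linear images of the fibers of $W$ for $h_{d,a}=\sum_{\chi(i)=a}t_{d,i}g_{d,i}$. So $P(y)$ vanishes for all $t$, and $f(W(g))=0$.

At $x_e=z_{e_1,\chi(e_2),\dots,\chi(e_k)}$, we have
$$P(y)=P(z)\prod_{d\ge2}\prod_{a\in[n]}\Big(\sum_{\chi(i)=a}t_{d,i}\Big)^{m/n}.$$
Thus $f(x)$ is a positive multiple of $P(z)$, and $f\ne0$. ∎

Let $f_\alpha$ be the mixed partial derivative of $f$ in the variables indexed by $\alpha$. It is zero unless $\alpha$ is a matching. Suppose $e\notin\alpha$ and $\alpha\cup e$ is a matching. Then $f_\alpha(Y(g))$ is multilinear in $g_{1,e_1},\dots,g_{k,e_k}$. Write $F_{\alpha,e}$ for its coefficient tensor, which depends only on $Y$ and the other vectors.

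Every monomial of $f_\alpha$ has exactly one variable with first index $e_1$, so
$$f_\alpha=\sum_{e':\,e'_1=e_1}x_{e'}f_{\alpha\cup e'}.$$
Fix $e'$, and let $B'=\{d:e'_d=e_d\}$. Among the vectors $g_{d,e_d}$, the factor $x_{e'}$ involves those with $d\in B'$, and $f_{\alpha\cup e'}$ involves the rest. Taking coefficient tensors gives
$$F_{\alpha,e}=f_{\alpha\cup e}(Y(g))\,Y+\sum_{e'\ne e,\ e'_1=e_1}A_{e'},\qquad A_{e'}=Y\Big[\bigotimes_{d\notin B'}g_{d,e'_d}\Big]\otimes Z_{e'}\in\mathcal I(Y), \tag{S.1}$$
for some tensors $Z_{e'}$. The factors $x_{e'}$ and $f_{\alpha\cup e'}$ involve disjoint sets of vectors. Hence, for Gaussian $g$,
$$\mathbb E\|A_{e'}\|^2=\|Y\|^2\,\mathbb Ef_{\alpha\cup e'}(Y(g))^2. \tag{S.2}$$

**Proposition 1.** An $n$-deficient tensor $W$ is a sum of at most $m^{k-1}$ products of two lower-order tensors, whose squared norms total at most $m^{k-1}\|W\|^2$.

*Proof.* Assume $W\ne0$. Choose a largest $\alpha$ such that $f_\alpha$ is a nonzero polynomial but $f_\alpha(W(g))=0$ for all $g$. The empty set qualifies, so $\alpha$ exists. As $f_\alpha$ is not constant, some $f_{\alpha\cup e}$ is nonzero. By maximality it does not vanish identically at $W(g)$.

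Choose $e\notin\alpha$ to maximize $\mathbb Eh^2$, where $h=f_{\alpha\cup e}(W(g))$. Then $\mathbb Eh^2>0$. Since $F_{\alpha,e}=0$, (S.1) gives $hW=-\sum A_{e'}$, a sum of $m^{k-1}-1$ terms. By (S.2),
$$\mathbb E\sum\|A_{e'}\|^2<m^{k-1}\|W\|^2\,\mathbb Eh^2.$$
So for some $g$ we have $\sum\|A_{e'}\|^2<m^{k-1}\|W\|^2h^2$. This forces $h\ne0$, and we divide by $h$. ∎

**Proposition 2.** Let $W$ be $n$-deficient, let $Y$ be arbitrary, and let $0<\eta<1$. With probability at least $1-\eta$,
$$\|Y-\Pi(Y)\|\le(n/\eta)^c\,\|Y-W\|.$$

*Proof.* Put $\omega=\|Y-\Pi(Y)\|$ and $\phi_j^2=\sum_{|\alpha|=j}f_\alpha(Y(g))^2$. By (S.1),
$$\|F_{\alpha,e}\|\ge\omega\,|f_{\alpha\cup e}(Y(g))|.$$
Fix $0\le j<m$ and $e$, and condition on all vectors except $g_{1,e_1},\dots,g_{k,e_k}$. Apply Lemma 4 to the vector with coordinates $f_\alpha(Y(g))$, where $\alpha$ ranges over the sets of size $j$ for which $\alpha\cup e$ is a matching of size $j+1$. Except with probability $2ku$,
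$$\phi_j^2\ge u^{2k}\sum_\alpha\|F_{\alpha,e}\|^2\ge u^{2k}\omega^2\sum_\alpha f_{\alpha\cup e}(Y(g))^2.$$
Take $u=\eta/(4km^{k+1})$. With probability at least $1-\eta/2$, these inequalities hold for all $j$ and $e$. Summing them over $e$ gives
$$\phi_j\ge\theta\,\phi_{j+1}\quad(0\le j<m),\qquad\text{where }\theta=u^km^{-k/2}\omega.$$

Suppose $\omega>0$. The number $\phi_m$ is the norm of the coefficient vector of $f$, so $\phi_0\ge\theta^m\phi_m>0$. Let $\xi=(W-Y)(g)$. Since $f$ is affine in each variable,
$$0=f(W(g))=\sum_\alpha f_\alpha(Y(g))\prod_{e\in\alpha}\xi_e.$$
Cauchy–Schwarz in each degree yields
$$\phi_0\le\sum_{j=1}^m\phi_j\|\xi\|^j\le\phi_0\sum_{j=1}^m(\|\xi\|/\theta)^j.$$
Therefore $\theta\le2\|\xi\|$. Finally $\mathbb E\|\xi\|^2=m^k\|Y-W\|^2$, and Markov's inequality at level $\eta/2$ completes the proof. ∎

### Proof of Theorem 4.1

We prove (c) and then (b) for every $(\mathscr S,n)$-deficient $M$, with $n^c$ in place of $r^c$. Lemma 1 then gives all three parts.

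*Blocks and number of terms.* Consider the step for $B$. Let $\mathscr S'$ consist of $\mathscr S$ and the sets not yet processed. This family is admissible, and $B$ is maximal in it. Suppose that $Y'$ has at most $R$ terms, all with blocks in $\mathscr S'$.

No block of $Y_0$ contains $B$, so each term of $Y_0[w_b]$ is a product over proper subsets of $B$. The same is true of $\Pi(Y'[w_b])$. The blocks of each $z_j$ lie in $\mathscr S'$ and are disjoint from $B$. Thus (2.1) has all its blocks in $\mathscr S'\setminus\{B\}$, and it has at most $R+R^2(R+n^c)$ terms. There are at most $2^K$ steps. So there are always at most $n^c$ terms, and the final ones are $\mathscr S$-atoms.

*The dual basis.* Given the $w_{b'}$ with $b'\ne b$, choose a unit tensor $z\in\mathcal Z$ orthogonal to them. By Lemma 4, for $0<u<1$ we have $|\langle z,w_b\rangle|\ge u^K$ except with probability $2Ku$. Hence $\zeta_b=z/\langle z,w_b\rangle$ exists almost surely. Moreover $\max_b\|\zeta_b\|\le n^c$, except with a probability that can be made smaller than any constant depending on $K$.

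Every $z\in\mathcal Z$ equals $\sum_b\langle z,w_b\rangle\zeta_b$. It follows that
$$Y'=Y_0+\sum_b\{Y'[w_b]-Y_0[w_b]\}\otimes\zeta_b. \tag{S.3}$$

*Part (c).* Subtracting (S.3) from (2.1) gives
$$\|Y''-Y'\|\le\sum_b\|\zeta_b\|\,\|\Pi(Y'[w_b])-Y'[w_b]\|.$$
Each $M[w_b]$ is $n$-deficient, so Proposition 2 applies conditionally on $w_b$. Also $\mathbb E\|(Y'-M)[w_b]\|^2=\|Y'-M\|^2$, given the earlier steps. Markov's inequality and a union bound give $\|Y''-Y'\|\le n^c\|Y'-M\|$, except with probability $2^{-K-1}$.

One complete run therefore ends within $n^c\|Y-M\|$ of $M$ with probability at least $1/2$. If any of the $N$ runs does so, the run closest to $Y$ ends within $(n^c+2)\|Y-M\|$ of $M$.

*Part (b).* We use induction on the order, orders zero and one being trivial. Start from $Y'=M$ and visit the same sets $B$. At each step use (S.3) in place of (2.1), so that the working tensor remains $M$. Choose the $w_b$ so that $\|\zeta_b\|\le n^c$ and $\|A[w_b]\|\le n^c\|A\|$ for every current term $A$. Gaussian products have these properties with positive probability.

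Expand $M[w_b]$ by Proposition 1, and expand $Y_0[w_b]$ term by term. The tensor $\zeta_b$ has order less than $K$, and it is a sum of at most $n^c$ products with blocks in $\{B'\in\mathscr S':B'\subseteq B^c\}$. By Lemma 1(i) and induction, it has such a decomposition with at most $n^c$ terms and total norm at most $n^c\|\zeta_b\|$.

Norms multiply under tensor products. So the step removes the block $B$ and multiplies both the number of terms and their total norm by at most $n^c$. After at most $2^K$ steps we have the required decomposition. Inequality (4.1) follows by the triangle inequality. By continuity, (4.1) also holds for limits of tensors of rank at most $r$. ∎

## S2 Properties of the estimator

**Lemma 3.** If $|R-Z|_L\le\tau'$ and $\mathcal U=\operatorname{PCA}_J(R)$, then
$$\|Z\|_{\mathscr S_L}\le2\|P_{\mathcal U}Z\|+4\|Z\|/\sqrt J+3\tau'.$$

*Proof.* For the selected $\rho$,
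$$|Z|_\rho\ge\tfrac12|R|_L-\tau'\ge\tfrac12|Z|_L-\tfrac32\tau'.$$
Let $P_i$ project the modes $B_i$ onto $U_i$. Then $Z=P_{\mathcal U}Z+P_1^\perp Z+P_1P_2^\perp Z$. Since $\operatorname{tr}\rho_i=1$, the eigenvalues of $\rho_i$ on $U_i^\perp$ are at most $1/J$. By the two upper bounds in (3.1), each of the last two terms has seminorm $|\cdot|_\rho$ at most $\|Z\|/\sqrt J$. The first has seminorm at most $\|P_{\mathcal U}Z\|$. ∎

### Proof of Theorem 4.2

Every element of $\mathcal W_J$ has rank at most $J^3$, which with Theorem 4.1(c) gives the rank bound. Put
$$\delta=\|M-M^\circ\|,\qquad\tau=|E|_L,\qquad\Delta_s=\|Y^{(s)}-M\|.$$
By Theorem 4.1(c), with probability at least $1-N2^{-N}$ every iteration satisfies $\|M_0-M^\circ\|\le\Lambda\|Y^{(s)}-M^\circ\|$, where $\Lambda=r^c$. Also, (4.1) holds for $M^\circ-M_0$ with a factor $\kappa=r^c$. Neither $\Lambda$ nor $\kappa$ depends on $J$.

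Fix an iteration. Let $Z=M-M_0$, $Z_j=P_{\mathcal W_j}^\perp Z$ and $\beta=\|Z\|+\delta$. Then
$$\|M^\circ-M_0\|\le\beta\le3\Lambda(\Delta_s+\delta).$$
Applying (4.1) to $\langle E,P_{\mathcal W_j}E\rangle$ gives $\|P_{\mathcal W_j}E\|\le J^c\tau$. This bound is deterministic, so the dependence of $\mathcal W_j$ on $E$ does not matter. The $j$th residual is $Z_j+E-P_{\mathcal W_j}E$, and Lemma 3 applies to $Z_j$ with $\tau'=(1+J^c)\tau$.

Let $\mathcal U_j$ be the subspace added at step $j$. Since $\mathcal U_j\subseteq\mathcal W_{j+1}$,
$$\|P_{\mathcal U_j}Z_j\|^2\le\|Z_j\|^2-\|Z_{j+1}\|^2.$$
Hence some $j<J$ has $\|P_{\mathcal U_j}Z_j\|\le\beta/\sqrt J$. For this $j$, Lemma 3 gives $\|Z_j\|_{\mathscr S_L}\le6\beta/\sqrt J+3\tau'$. Therefore
$$\|Z_j\|^2=\langle Z_j,M-M^\circ\rangle+\langle Z_j,M^\circ-M_0\rangle\le\delta\|Z_j\|+\kappa\beta\big(6\beta/\sqrt J+3\tau'\big),$$
and so
$$\|Z_J\|\le\|Z_j\|\le\delta+\sqrt{6\kappa}\,J^{-1/4}\beta+\sqrt{3\kappa\beta\tau'}.$$

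Put $\gamma=\varepsilon/(12\Lambda)$, and choose $c_1$ so that $\sqrt{6\kappa}\,J^{-1/4}\le\gamma/2$. The last square root is at most $\gamma\beta/2+3\kappa\tau'/(2\gamma)$. Since $\Delta_{s+1}\le\|Z_J\|+\tau'$, we obtain
$$\Delta_{s+1}\le\delta+\frac\varepsilon4(\Delta_s+\delta)+r^c\tau.$$
Each entry of $E$ is at most $\tau$ in absolute value, so $\Delta_0\le\sqrt N\tau$. Iterate $\lceil\log_2N\rceil$ times and use $(1+\varepsilon/4)/(1-\varepsilon/4)\le1+\varepsilon$. ∎

### Proof of Theorem 4.3

We use Talagrand's comparison inequality in the following form (Vershynin, 2018, Section 8.6). Let $\mathcal K$ be a symmetric subset of the unit ball, and let $G$ be standard Gaussian. Under Assumption 1, with probability at least $1-2e^{-x^2}$,
$$\sup_{A\in\mathcal K}\langle E,A\rangle\le C\sigma\Big\{\mathbb E\sup_{A\in\mathcal K}\langle G,A\rangle+x\Big\}. \tag{S.4}$$
The norm $|\cdot|_L$ is such a supremum. By Lemma 5, $|E|_L\le C\sigma\sqrt L$ except with probability $2e^{-L}$.

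Every tensor has rank at most $N$, and every family $\mathscr S_L$ occurs in (3.2) at a level no larger than $L$. It thus suffices to prove (4.2) for a candidate $i_0=(r_0,L^*)$ and a fixed $M^\circ$ with $\operatorname{rk}_{L^*}M^\circ\le r_0$.

For each candidate $i=(r,L)$, put $\ell_i=\|\widehat M_i-M\|^2$ and $\operatorname{pen}_i=\sigma^2r^{c_2}L$. By Theorem 4.2, $\widehat M_i$ lies in the closure of $\{\operatorname{rk}_L\le r^c\}$. Let $M_i$ be a nonrandom point of this closure nearest to $M$. Then $\|M_i-M\|\le\sqrt{\ell_i}$ and $\|\widehat M_i-M_i\|\le2\sqrt{\ell_i}$.

Let $\Omega$ be the event that the bound of Theorem 4.2 holds for $i_0$ and that, for every $i$,
$$|E|_L\le C\sigma\sqrt L,\qquad|\langle E,M_i-M\rangle|\le C\sigma\sqrt L\,\|M_i-M\|.$$
There are at most $2^KN$ candidates and $L\ge\sqrt N$, so $\mathbb P(\Omega^c)\le CN^{-2}$.

On $\Omega$, applying (4.1) to $\widehat M_i-M_i$ and taking $c_2$ large enough gives
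$$2|\langle E,\widehat M_i-M\rangle|\le r^c\sigma\sqrt{L\ell_i}\le\varepsilon\ell_i+\operatorname{pen}_i.$$
Now $\|X-\widehat M_i\|^2=\|E\|^2+\ell_i-2\langle E,\widehat M_i-M\rangle$. The minimizing property in (3.2) therefore yields
$$(1-\varepsilon)\|\widehat M-M\|^2\le(1+\varepsilon)\ell_{i_0}+2\operatorname{pen}_{i_0}.$$
Theorem 4.2 gives $\ell_{i_0}\le(1+\varepsilon)^3\|M-M^\circ\|^2+r_0^c\sigma^2L^*$. As $(1+\varepsilon)^4/(1-\varepsilon)\le1+7\varepsilon$, the required bound holds on $\Omega$.

The candidate $(2,N)$ returns $X$, because no set is visited in its rounding step. Hence $\|X-\widehat M\|^2\le C\sigma^2N$ always, and $\mathbb E\|\widehat M-M\|^4\le C\sigma^4N^2$. By Cauchy–Schwarz, $\Omega^c$ contributes at most $C\sigma^2$ to the risk. This proves (4.2).

For a format, take $L=\max\{\nu(\mathbb F),\sqrt N\}$. All free sets belong to $\mathscr S_L$, so Theorem 4.1(a) bounds $\operatorname{rk}_L$ on $\mathbb F_p$ independently of the sizes. ∎

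### Proof of Theorem 4.4

(a) Let $B$ be free with $p_B=\nu$, and let $w$ be a product of unit vectors over the other modes. Then $\mathbb F_p$ contains the $\nu$-dimensional linear space $V_B\otimes w$. Under white Gaussian noise, the minimax risk on this space is $\sigma^2\nu$.

For the upper bound, let $\mathscr S$ be the family of free sets, and let $\overline M$ be a least squares estimator over the closure of $\mathbb F_p$. By Theorem 4.1,
$$\|\overline M-M\|^2\le2\langle E,\overline M-M\rangle\le C_{\mathbb F}\|E\|_{\mathscr S}\|\overline M-M\|.$$
Replacing each unit sphere in the definition of $\|\cdot\|_{\mathscr S}$ by a $1/(2K)$-net loses at most a factor 2, and leaves at most $e^{C\nu}$ atoms. Assumption 1 and a union bound give $\mathbb E\|E\|_{\mathscr S}^2\le C\sigma^2\nu$.

(b) Suppose such an estimator exists. We may take $\sigma=1$ and $\eta<1/2$. Fix an integer $s\ge4K/\eta$, and put
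$$q=\lfloor N^{1/s}\rfloor,\qquad k_d=\lfloor\log_qp_d\rfloor,\qquad k=\sum_dk_d.$$
For large $N$ we have $3\le k\le2s$ and $q^k\ge N/q^K\ge N^{1-\eta/4}$. Pass to a subsequence on which the $k_d$ are constant. With $\lambda^2=q^{k(1-\eta)/2}$, we have $N^{1/2-\eta}=o(\lambda^2)$.

Take an instance of order-$k$ tensor PCA with this $\lambda$. Merge its modes into groups of $k_1,\dots,k_K$ modes, and pad with fresh noise to size $p_1\times\cdots\times p_K$. The result is $X=M+G$, where $M$ is either zero or a rank-one tensor of norm $\lambda$. In both cases $M\in\mathbb F_p$.

With fresh standard Gaussian noise $G'$, form $X_\pm=(X\pm G')/\sqrt2$. These are independent given $M$. Apply the estimator to $X_+$ to obtain $\check M$, and reject when
$$\langle\check M,X_-\rangle>\lambda\|\check M\|/2.$$
Under the null, this has probability at most $e^{-\lambda^2/8}$. Under the alternative, $\|\check M-M/\sqrt2\|=o_P(\lambda)$, so the test rejects with probability tending to one.

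The test need not know the sizes. It can try all of the polynomially many with $p_d\ge q^{k_d}$ and $N<(q+1)^s$, and reject if any trial rejects. This contradicts Assumption 2. ∎

## S3 Technical lemmas

**Lemma 4.** Let $Q$ be a $k$-linear map into a Euclidean space, and let $\|Q\|$ be the Frobenius norm of its coefficient array. For independent standard Gaussian vectors and $u>0$,
$$\mathbb P\{\|Q(g_1,\dots,g_k)\|<u^k\|Q\|\}\le2ku.$$

*Proof.* Let $k=1$ and $\|Q\|=1$, and let $s_i$ be the singular values of $Q$. The probability is at most
$$\sqrt e\ \mathbb E\exp\Big(-\frac{\|Qg\|^2}{2u^2}\Big)=\sqrt e\prod_i(1+s_i^2/u^2)^{-1/2}\le\sqrt e\,(1+u^{-2})^{-1/2}\le2u.$$
For general $k$, insert the vectors one at a time and apply this bound to the remaining coefficient array. ∎

**Lemma 5.** If $G$ is standard Gaussian and $L\ge L_0$, then $\mathbb E|G|_L^2\le CL$.

*Proof.* There are at most $3^K$ groupings, so fix one. Its dimensions satisfy $n_1,n_2,n_3\le L$ and $n_1n_2n_3\le L^2$. For feasible $\rho$, the identity $\rho^\Gamma=\rho$ gives
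$$|G|_\rho^2\le n_3+\|(\mathbf G\mathbf G^\top-n_3I)^\Gamma\|_{\rm op}.$$
Let $G'$ be an independent copy of $G$. The tensors $A=(G+G')/\sqrt2$ and $A'=(G-G')/\sqrt2$ are independent and standard Gaussian, and $\mathbf G\mathbf G^\top-\mathbf G'\mathbf G'^\top=\mathbf A\mathbf A'^\top+\mathbf A'\mathbf A^\top$. By Jensen's inequality, it suffices to show $\mathbb E\|H\|_{\rm op}\le CL$ for
$$H_{(i,j),(i',j')}=\sum_{v=1}^{n_3}A_{ij'v}A'_{i'jv}.$$

For pairings $\alpha,\beta$ of $[2\ell]$, let $\#(\alpha,\beta)$ count the cycles in their union. Then $\ell-\#(\alpha,\beta)$ is a metric, being half the transposition distance between the two involutions. Let $\gamma=\{(2,3),\dots,(2\ell,1)\}$ and $\gamma'=\{(1,2),\dots,(2\ell-1,2\ell)\}$, so that $\#(\gamma,\gamma')=1$. Wick's formula gives
$$\mu(n_1,n_2,n_3):=\mathbb E\operatorname{tr}(HH^\top)^\ell=\sum_{\alpha,\beta}n_1^{a_1}n_2^{a_2}n_3^{a_3},$$
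where
$$a_1=\#(\alpha,\gamma)+\#(\beta,\gamma'),\qquad a_2=\#(\alpha,\gamma')+\#(\beta,\gamma),\qquad a_3=\#(\alpha,\beta).$$
The triangle inequality along paths from $\gamma$ to $\gamma'$ shows that any two of $a_1,a_2,a_3$ sum to at most $2\ell+2$.

Choose real numbers $n_i'\in[n_i,L]$ with product $L^2$, and set $x_i=\lceil L/n_i'\rceil$. Then
$$n_1\le x_2x_3,\qquad n_2\le x_1x_3,\qquad n_3\le x_1x_2,\qquad L\le x_1x_2x_3\le8L.$$
Let $x=\max_ix_i\ge L^{1/3}$. Bounding the exponents of the other two variables by $2\ell+2$ gives
$$\mu(n_1,n_2,n_3)\le\sum_{\alpha,\beta}x_1^{a_2+a_3}x_2^{a_1+a_3}x_3^{a_1+a_2}\le(8L/x)^{2\ell+2}\mu_*,$$
where $\mu_*$ is one of $\mu(1,x,x)$, $\mu(x,1,x)$ and $\mu(x,x,1)$.

In these three cases $H$ is, up to permuting columns, the ordinary or Kronecker product of two independent $x\times x$ Gaussian matrices. The operator norm of each has $2\ell$th moment at most $\{C(x+\ell)\}^\ell$. Hence $\mu_*\le x^2\{C(x+\ell)\}^{2\ell}$.

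Take $\ell=\lceil\log(2L)\rceil$, so that $\ell\le Cx$. Then $\mu(n_1,n_2,n_3)\le(CL)^{2\ell+2}$, and $\mathbb E\|H\|_{\rm op}\le(CL)^{1+1/\ell}\le C'L$. ∎

## References

- Aubrun, G. (2012). Partial transposition of random states and non-centered semicircular distributions. *Random Matrices Theory Appl.*
- Barak, B. and Moitra, A. (2016). Noisy tensor completion via the sum-of-squares hierarchy. *COLT*.
- Barron, A., Cohen, A., Dahmen, W. and DeVore, R. (2008). Approximation and learning by greedy algorithms. *Ann. Statist.*
- Bik, A., Draisma, J. and Eggermont, R. (2019). Polynomials and tensors of bounded strength. arXiv:1805.01816.
- Bik, A., Draisma, J., Lampert, A. and Ziegler, T. (2025). Strength and partition rank under limits and field extensions. arXiv:2502.10007.
- Birgé, L. and Massart, P. (2001). Gaussian model selection. *J. Eur. Math. Soc.*
- Cai, C., Chen, R. and Xiao, H. (2019). Hybrid Kronecker product decomposition and approximation. arXiv:1912.02955.
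- Chen, R., Yang, D. and Zhang, C.-H. (2022). Factor models for high-dimensional tensor time series. *J. Amer. Statist. Assoc.*
- Chen, W. and Lam, C. (2024). Rank and factor loadings estimation in time series tensor factor model by pre-averaging. *Ann. Statist.*
- de Silva, V. and Lim, L.-H. (2008). Tensor rank and the ill-posedness of the best low-rank approximation problem. *SIAM J. Matrix Anal. Appl.*
- d'Orsi, T., Nasser, R., Novikov, G. and Steurer, D. (2022). Higher degree sum-of-squares relaxations robust against oblivious outliers. arXiv:2211.07327.
- Draisma, J. and Karam, T. (2023). On subtensors of high partition rank. arXiv:2303.03485.
- Halko, N., Martinsson, P.-G. and Tropp, J. (2011). Finding structure with randomness. *SIAM Rev.*
- Hegde, C., Indyk, P. and Schmidt, L. (2015). Approximation algorithms for model-based compressive sensing. *IEEE Trans. Inform. Theory*.
- Hopkins, S., Shi, J. and Steurer, D. (2015). Tensor principal component analysis via sum-of-squares proofs. *COLT*.
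- Karam, T. (2022). High-rank subtensors of high-rank tensors. arXiv:2207.08030.
- Karam, T. (2023). The interplay between bounded ranks of tensors arising from partitions. arXiv:2310.11356.
- Li, C., Khan, M. E., Sun, Z., Niu, G., Han, B., Xie, S. and Zhao, Q. (2018). Beyond unfolding: exact recovery of latent convex tensor decomposition under reshuffling. arXiv:1805.08465.
- Montanaro, A. (2013). Weak multiplicativity for random quantum channels. *Comm. Math. Phys.*
- Richard, E. and Montanari, A. (2014). A statistical model for tensor PCA. *NeurIPS*.
- Tang, R., Yuan, M. and Zhang, A. R. (2023). Mode-wise principal subspace pursuit and matrix spiked covariance model. arXiv:2307.00575.
- Tomioka, R. and Suzuki, T. (2013). Convex tensor decomposition via structured Schatten norm regularization. arXiv:1303.6370.
- Vershynin, R. (2018). *High-Dimensional Probability*. Cambridge University Press.
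- Zhang, A. and Xia, D. (2018). Tensor SVD: statistical and computational limits. *IEEE Trans. Inform. Theory*.
- Zhang, X., Li, G., Liu, C. C. and Guo, J. (2022). Tucker tensor factor models: matricization and mode-wise PCA estimation. arXiv:2206.02508.
- Zhou, Y., Zhang, A. R., Zheng, L. and Wang, Y. (2022). Optimal high-order tensor SVD via tensor-train orthogonal iteration. *IEEE Trans. Inform. Theory*.
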